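\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\dd}{\mathbb{D}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\Nij}{\mathcal{N}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\im}{\mathrm{Im}\,}

\numberwithin{equation}{section}
\newtheoremstyle{ital}{12pt}{12pt}{\itshape}{}{}{:}{ }{\textbf{(#2)} \textsc{#1}\thmnote{ [#3]}}
\newtheoremstyle{upr}{12pt}{12pt}{}{}{}{:}{ }{\textbf{(#2)} \textsc{#1}}
\theoremstyle{ital}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Defn}[equation]{Definition}
\theoremstyle{upr}
\newtheorem{Rmk}[equation]{Remark}
\newenvironment{Pf}{\par\noindent{\sc Proof:} }{\quad$\blacksquare$\par\medskip}

\title{Singular sections and the canonical class of a symplectic $4$-manifold}
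\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We give a short proof of Taubes' theorem that the canonical class of a closed symplectic four-manifold with $b_+>1$ is dual to an embedded symplectic surface. This includes the case treated by Donaldson and Smith with Lefschetz pencils. The only estimates we need for the Seiberg-Witten equations come from the maximum principle and integration by parts. A complex gauge transformation then yields, in the limit, a section of the canonical bundle which is holomorphic for a Sobolev connection. The Newton-Puiseux method shows that its divisor is a pseudoholomorphic curve.
\end{abstract}

\section{Introduction}

A symplectic form on a four-manifold $X$ determines a class $K_X\in H^2(X;\zz)$, the first Chern class of the bundle $K=\Lambda^{2,0}$ for any compatible almost-complex structure $J$. This paper gives a short proof of the following result.

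\begin{Thm}[Taubes]\label{main}
If $(X,\omega)$ is a closed connected symplectic four-manifold with $b_+(X)>1$, then the Poincar\'e dual of $K_X$ in $H_2(X;\zz)$ is the class of a smooth embedded symplectic surface.
\end{Thm}

\noindent The surface may be disconnected, and it is empty if $K_X=0$. The main theorem of Donaldson and Smith \cite{DS} is the case in which $b_+>1+b_1$ and $[\omega]$ is proportional to a rational class. Neither hypothesis is needed here.

Two proofs are known, and both are long. Taubes \cite{T2} studies the Seiberg-Witten equations with a large parameter $r$. He proves pointwise bounds on the whole curvature, a monotonicity formula, convergence to vortices on the scale $r^{-1/2}$, exponential decay, and a regularity theorem for the limiting set. Donaldson and Smith start from the existence of Lefschetz pencils \cite{Don}. They form the relative Hilbert scheme, compute a Gromov invariant for its sections by means of an obstruction bundle, and then deal with the diagonal strata, with bubbling and with the smoothing of divisors. Their method was developed further by Smith \cite{Smith} and Usher \cite{Usher}. Our proof begins with Taubes' equations, so unlike \cite{DS} it uses gauge theory. It uses none of the results just listed, although we shall prove a regularity statement of our own.

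The K\"ahler case suggests how to proceed. There the spinor $\alpha$ of a solution has the form $e^{-\phi}s$, with $s$ a holomorphic section of $K$. The factor $e^{-\phi}$ carries all the concentration which occurs as $r\to\infty$, and the curve is just the divisor of $s$. The function $\phi$ solves a Poisson equation which makes sense for any $J$. We shall see that multiplication by $e^{\phi}$ still removes the concentration, because the Nijenhuis tensor contributes only a term of first order in $\phi$. In the limit we obtain a bounded section $s$ which is holomorphic for a connection of class $W^{1,5/4}$. This is enough regularity for $s$ to have an effective divisor on almost every member of a family of $J$-holomorphic discs. These divisors form a multi-valued solution of a Cauchy-Riemann equation in one variable, and its branches can be separated in the same way as those of an algebraic function.

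Several parts of the argument are borrowed. The contents of section 2 and the dimension count at the end of section 6 are due to Taubes \cite{T1,T2}; we include the proofs, which are brief. Complex gauge transformations are the usual tool for vortices on K\"ahler manifolds \cite{Bradlow}. Singular unit sections appear as limits of abelian Higgs fields in the work of Hong, Jost and Struwe \cite{HJS} and of Parise, Pigati and Stern \cite{PPS}. Our regularity statement is a version of \cite[Proposition 6.1]{T2} and of the theorem of Rivi\`ere and Tian \cite{RT}. Slicing by discs, multi-valued graphs, induction on multiplicity and unique continuation all come from those two papers, and deducing a density bound from an isoperimetric inequality is a standard device in the theory of currents \cite{FF}. The two steps which appear to be new are the use of $e^\phi$ for non-integrable $J$ in \eqref{limit}, and the Puiseux argument \eqref{puiseux}. The second makes it unnecessary to prove separately that singular points cannot accumulate.

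Apart from linear elliptic theory, we quote four pieces of textbook material: the definition and conjugation symmetry of the Seiberg-Witten invariant, Gehring's lemma, the solution of the Beltrami equation, and basic facts on pseudoholomorphic curves. Each is stated where it is used.

\medskip
\noindent\textbf{Outline of the paper:}
\begin{enumerate}
\item The equations on $K$ have solutions for all $r$, and these satisfy simple estimates (section 2).
\item As $r\to\infty$ we obtain the section $s$ and a closed $(1,1)$-current $T$, which plays the role of its divisor (section 3).
\item Near each point of its support, $T$ is described by a continuous multi-valued function of one complex variable (section 4).
\item Such a function has isolated branch points (section 5).
\item Hence $T$ is a $J$-holomorphic cycle. For generic $J$ its components are embedded and disjoint, and the theorem follows (section 6).
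\end{enumerate}
Two standard local lemmas are proved in the Appendix.

\section{The Seiberg-Witten equations}

Fix a compatible $J$ and the associated metric. We write $\|\cdot\|$ for the $L^2$ norm and define $\Lambda$ by $F\wedge\omega=(\Lambda F)\,\mathrm{vol}$. The Nijenhuis tensor is the bundle map $\Nij:\Lambda^{1,0}\to\Lambda^{0,2}$ given by $\Nij\gamma=(d\gamma)^{0,2}$. The letter $C$ denotes constants which do not depend on $r$ or on the solution considered.

Let $E$ be a Hermitian line bundle and $r>0$. The equations for a unitary connection $A$ on $E$ and a pair $\psi=(\alpha,\beta)\in\Omega^0(E)\oplus\Omega^{0,2}(E)$ are
\begin{equation}\label{SW}
\db_A\alpha+\db_A^*\beta=0,\qquad F_A^{0,2}=r\,\bar\alpha\beta,\qquad i\Lambda F_A=r(1-|\alpha|^2+|\beta|^2).
\end{equation}
After rescaling $\psi$, these are the Seiberg-Witten equations for the canonical spin$^c$ structure twisted by $E$, with a particular self-dual perturbation. We use two standard facts \cite{Morgan,HT}.

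First, $D_A=\sqrt2(\db_A+\db_A^*)$ is the Dirac operator. For all $A$ and $\psi$ the Lichnerowicz formula gives, pointwise,
\begin{equation}\label{Lich}
\langle D_A^2\psi,\psi\rangle=\langle\nabla^*\nabla\psi+R\psi,\psi\rangle+i\Lambda F_A\,(|\beta|^2-|\alpha|^2)+4\,\re\langle F_A^{0,2}\alpha,\beta\rangle ,
\end{equation}
where the endomorphism $R$ does not depend on $A$.

Second, suppose that $b_+>1$ and that $E$ is the trivial bundle $\cc$ or $K$, so that the equations modulo gauge have index zero. Call a solution \emph{regular} if $\psi\not\equiv0$ and the kernel of the linearised equations consists of infinitesimal gauge transformations. If for some $r$ all solutions are regular, then they form finitely many gauge orbits, and the parity of their number is the Seiberg-Witten invariant $SW(E)\in\zz/2$. This is independent of $r$. The two spin$^c$ structures are conjugate, so $SW(K)=SW(\cc)$.

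We also need two identities which hold for any $A$ and $\alpha$:
\begin{align}
F_A^{0,2}\alpha&=\db_A\db_A\alpha+\Nij\partial_A\alpha,\label{id1}\\
|\alpha|^2F_A&=d(\bar\alpha\nabla_A\alpha)-\overline{\nabla_A\alpha}\wedge\nabla_A\alpha.\label{id2}
\end{align}
Multiplying the second by $i\omega$ and integrating gives
\begin{equation}\label{id3}
\|\nabla_A\alpha\|^2=2\|\db_A\alpha\|^2+\int_X i\Lambda F_A\,|\alpha|^2 .
\end{equation}

\begin{Lem}\label{est}
For large $r$, every solution of \eqref{SW} satisfies
\begin{enumerate}
\item $|\alpha|^2\le2$ and $i\Lambda F_A\ge-C$;
\item $r\|\db_A\alpha\|^2+\|F_A^{0,2}\|^2\le C\|\nabla_A\alpha\|^2$;
\item $\frac12\|\nabla_A\alpha\|^2+r\|1-|\alpha|^2\|^2+r\|\beta\|^2\le 2\pi\,c_1(E)\cdot[\omega]$.
\end{enumerate}
\end{Lem}

\begin{Pf}
For a solution, the last two terms of \eqref{Lich} add up to $r(|\psi|^4-|\alpha|^2+|\beta|^2)$. At a maximum of $|\psi|$ we have $\re\langle\nabla^*\nabla\psi,\psi\rangle\ge0$. Hence $|\psi|^2\le1+C/r$ everywhere, which gives (1).

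Put $Y=\|\db_A\alpha\|^2+r\|\bar\alpha\beta\|^2$. Pairing \eqref{id1} with $\beta$ and using the first two equations, we find
\[Y=\int_X\langle\Nij\partial_A\alpha,\beta\rangle\le C\|\nabla_A\alpha\|\,\|\beta\|.\]
Integrating \eqref{Lich} for the spinor $(0,\beta)$ and using the third equation gives
\[2\|\db_A\alpha\|^2=2\|\db_A^*\beta\|^2\ge\int_X(i\Lambda F_A-C)|\beta|^2\ge(r-C)\|\beta\|^2-r\|\bar\alpha\beta\|^2 .\]
Thus $r\|\beta\|^2\le4Y$ for large $r$. It follows that $rY\le C\|\nabla_A\alpha\|^2$, which is (2).

Finally, $e=\int i\Lambda F_A$ equals $2\pi\,c_1(E)\cdot[\omega]$, and by \eqref{id3}
\begin{align*}
\|\nabla_A\alpha\|^2&=2\|\db_A\alpha\|^2+e-\int_Xi\Lambda F_A\,(1-|\alpha|^2)\\
&\le 2Y+e-r\|1-|\alpha|^2\|^2-r\|\beta\|^2 .
\end{align*}
Since $2Y\le\frac12\|\nabla_A\alpha\|^2$ for large $r$, this proves (3).
\end{Pf}

\begin{Prop}\label{exist}
If $b_+>1$, the equations \eqref{SW} with $E=K$ have a solution for every $r>0$.
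\end{Prop}

\begin{Pf}
An empty set of solutions would give $SW(K)=0$, so it suffices to show that $SW(\cc)=1$. Take $E=\cc$ and $r$ large. By (3), the only solution up to gauge is $(A,\alpha,\beta)=(d,1,0)$. To see that it is regular, let $(\dot A,\dot\alpha,\dot\beta)$ solve the linearised equations and put $\gamma=d\dot\alpha+\dot A$. Then
\[\gamma^{0,1}=-\db^*\dot\beta,\qquad\db\gamma^{0,1}+\Nij\gamma^{1,0}=r\dot\beta,\qquad i\Lambda d\dot A=-2r\,\re\dot\alpha .\]
Pairing the middle equation with $\dot\beta$ gives $\|\gamma^{0,1}\|^2+r\|\dot\beta\|^2\le C\|\gamma\|\|\dot\beta\|$, so the left side is at most $C\|\gamma\|^2/r$. The terms of order $\epsilon^2$ in \eqref{id3}, for the pair $(d+\epsilon\dot A,1+\epsilon\dot\alpha)$, give
\[\|\gamma\|^2=2\|\gamma^{0,1}\|^2-4r\|\re\dot\alpha\|^2 .\]
For large $r$ we conclude that $\gamma$, $\dot\beta$ and $\re\dot\alpha$ vanish. So $(\dot A,\dot\alpha,\dot\beta)$ is an infinitesimal gauge transformation.
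\end{Pf}

\section{The limiting section}

From now on $b_+>1$ and $E=K$. Put $q=5/4$. Any exponent with $1<q<4/3$ would do.

\begin{Prop}\label{limit}
There are a section $u$ of $K$ with $|u|=1$ almost everywhere, a real function $\phi$ which is bounded above, and a unitary connection $A'$, all of class $W^{1,q}$, with the following properties.
\begin{enumerate}
\item The section $s=e^\phi u$ satisfies $\db_{A'}s=0$.
\item The real closed current $T$, given in local unitary trivialisations by $T=\frac1{2\pi i}d(\bar u\,du)$, has type $(1,1)$.
\item The section $u$ is smooth outside the support $S$ of $T$.
\end{enumerate}
\end{Prop}

\begin{Pf}
Choose solutions $(A_r,\alpha_r,\beta_r)$ with $r\to\infty$. By \eqref{est}, the norms of $\nabla_{A_r}\alpha_r$ and $F_{A_r}^{0,2}$ in $L^2$ are bounded, while those of $\db_{A_r}\alpha_r$ and $1-|\alpha_r|^2$ tend to zero. Fix a smooth unitary connection $A_0$, and choose gauges in which $A_r-A_0$ is co-closed with bounded harmonic part.

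The mean value $c$ of $i\Lambda F_{A_r}$ does not depend on $r$. With $\Delta=d^*d$, define $\phi_r$ by
\[\Delta\phi_r=c-i\Lambda F_{A_r},\qquad\int_X\phi_r=0 .\]
The function $\Delta\phi_r$ is bounded above by a constant and has integral zero, so it is bounded in $L^1$. The Green's function of $\Delta$ is bounded below and, since $q<4/3$, lies in $W^{1,q}$ uniformly in the pole. Hence $\phi_r\le C$ and $\phi_r$ is bounded in $W^{1,q}$.

Now set $A_r'=A_r+(\partial-\db)\phi_r$. Because $\omega$ is closed, $(\partial-\db)\phi_r$ is a constant multiple of the co-exact form $*d(\phi_r\omega)$, and $i\Lambda d(\partial-\db)\phi_r=\Delta\phi_r$. Therefore
\[i\Lambda F_{A_r'}=c,\qquad F_{A_r'}^{0,2}=F_{A_r}^{0,2}+2\Nij\partial\phi_r .\]
So the self-dual curvature of $A'_r$ is bounded in $L^q$, and $A_r'-A_0$ is co-closed with bounded harmonic part. The elliptic estimate for $d^*\oplus d^+$ bounds $A_r'-A_0$ in $W^{1,q}$. It follows that $A_r-A_0$ is bounded in $L^q$. As $|\alpha_r|^2\le2$, the sections $\alpha_r$ are bounded in $W^{1,q}$.

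Pass to a subsequence along which $\phi_r,A_r',\alpha_r$ converge weakly in $W^{1,q}$, and almost everywhere, to $\phi,A',u$. Then $|u|=1$, and $\alpha_r\to u$ in $L^p$ for all finite $p$. The connections $A_r$ converge weakly in $L^q$ to $A=A'-(\partial-\db)\phi$. Hence $\nabla_{A_r}\alpha_r\to\nabla_Au$ as distributions, and so weakly in $L^2$. In particular $\db_Au=0$. This gives (1), since $\db_{A'}(e^\phi u)=e^\phi\,\db_Au$.

The form $\bar u\nabla_Au$ is imaginary, because $|u|=1$, and its $(0,1)$ part is zero. So $\nabla_Au=0$. In a local trivialisation this says $A=-\bar u\,du$, and therefore $T=\frac i{2\pi}F_A=\lim\frac i{2\pi}F_{A_r}$. By \eqref{id2},
\[F_{A_r}^{0,2}=(1-|\alpha_r|^2)F_{A_r}^{0,2}-\overline{\partial_{A_r}\alpha_r}\wedge\db_{A_r}\alpha_r+\big(d(\bar\alpha_r\nabla_{A_r}\alpha_r)\big)^{0,2}.\]
The first two terms on the right tend to zero in $L^1$. The third tends to zero as a distribution, since $\bar\alpha_r\nabla_{A_r}\alpha_r$ converges weakly to $\bar u\nabla_Au=0$. This proves (2).

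Outside $S$ we have $d(A-A_0)=-F_{A_0}$ and $d^*(A-A_0)=0$. So $A$ is smooth there, and so is its parallel section $u$.
\end{Pf}

\section{Slicing by holomorphic discs}

Write $\dd$ for the open unit disc in $\cc$.

\begin{Defn}
A \emph{foliated chart} is an orientation-preserving embedding $\dd\times\dd\to X$, with co-ordinates $(z,t)$, for which each \emph{leaf} $z\mapsto(z,t)$ is $J$-holomorphic.
\end{Defn}

\noindent In such a chart the $(1,0)$-forms annihilate $\partial/\partial\bar z$. They therefore have a basis
\[\theta_1=dt-\mu\,d\bar t,\qquad\theta_2=dz-b\,d\bar t,\]
where $\mu,b$ are smooth functions and the orientation forces $|\mu|<1$. The area form $\varpi=\frac i2dt\wedge d\bar t$ is a positive multiple of $i\theta_1\wedge\bar\theta_1$. A graph $z=z(t)$ is $J$-holomorphic when $\theta_1\wedge\theta_2$ vanishes on it, that is, when
\begin{equation}\label{CR}
z_{\bar t}+\mu(z,t)\,z_t=b(z,t).
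\end{equation}
The implicit function theorem supplies many foliated charts. The next lemma is proved in the Appendix.

\begin{Lem}\label{discs}
Given $x\in X$ and a complex line $\ell\subset T_xX$, there is a smooth family of foliated charts $v_m$, $m\in\dd$, with $v_m(0,0)=x$, such that $(z,m)\mapsto v_m(z,0)$ is a local diffeomorphism for $\frac12<|z|<1$. The charts can be taken arbitrarily small, with the tangent at $x$ to the leaf of $v_0$ arbitrarily close to $\ell$.
\end{Lem}

\noindent We first compute the slices of $T$. Sums over a divisor are always taken with multiplicity.

\begin{Lem}\label{slices}
In any foliated chart there are effective divisors $Z(t)$ on $\dd$, defined for almost every $t$, such that for all test functions $f$
\[\int f\,T\wedge\varpi=\int_\dd\ \sum_{z\in Z(t)}f(z,t)\ \varpi .\]
\end{Lem}

\begin{Pf}
Trivialise $K$ over the chart. By \eqref{limit}, $s_{\bar z}+as=0$ for a function $a$ of class $W^{1,q}$. By Fubini's theorem, on almost every leaf $u,s,a$ are locally of class $W^{1,q}$, the equation holds, and $s\not\equiv0$. In two dimensions $W^{1,q}\subset L^{10/3}$, and $10/3>2$. So on such a leaf we can locally solve $\hat a_{\bar z}=a$ with $\hat a$ continuous and of class $W^{1,10/3}$. Then $G=e^{\hat a}s$ is holomorphic, by Weyl's lemma, and
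\[u=e^{-i\,\im\hat a}\,G/|G| .\]
Thus on the leaf $\frac1{2\pi i}d(\bar u\,du)$ is the divisor $Z(t)$ of $G$. The left side of the required formula is $\frac1{2\pi i}\int\bar u\,du\wedge df\wedge\varpi$. This involves only derivatives along the leaves, so the formula follows by integrating over $t$.
\end{Pf}

\noindent In particular $T\wedge\varpi$ is a positive measure, and the formula extends to Borel functions $f$ which are integrable for this measure. The fact that the slices have integer weights leads to an isoperimetric inequality.

\begin{Lem}\label{iso}
The current $T$ is positive, so its coefficients are measures dominated by a multiple of $\nu=T\wedge\omega$. There are constants $\rho_0,C>0$ such that, for any smooth $\chi:X\to[0,1]$ whose support has diameter less than $\rho_0$,
\[\nu(\{\chi=1\})\le C\,\mathbf M(d\chi\wedge T)^2 ,\]
where $\mathbf M$ denotes total variation.
\end{Lem}

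\begin{Pf}
The non-negative $(1,1)$-forms at a point $x$ make up a round cone in $\rr^4$. Its boundary rays correspond, by taking kernels, to the complex lines in $T_xX$. An interior point is a positive combination of four independent boundary vectors, and remains so if these are moved slightly. By \eqref{discs}, any strictly positive $(1,1)$-form can therefore be written near $x$ as $\sum_{k=1}^4f_k\varpi_k$, where the $f_k$ are smooth and positive and the $\varpi_k$ are the area forms of four foliated charts. With \eqref{slices}, this shows that $T$ is positive.

Apply the same decomposition to $\omega$. As $X$ is compact, it is now enough to prove the inequality for the measure $T\wedge\varpi$, with $\chi$ supported in a fixed compact part of one foliated chart. Put $F(t)=\sum_{z\in Z(t)}\chi(z,t)$. Since $T$ is closed, for any $1$-form $\xi$ on the $t$-plane
\[\int F\,d\xi=\int T\wedge\chi\,d\xi=-\int T\wedge d\chi\wedge\xi .\]
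So $F$ has compact support and total variation at most $C\,\mathbf M(d\chi\wedge T)$. By Sobolev's inequality in the plane, the same bound holds for $\|F\|_{L^2}$. The number $k(t)$ of points of $Z(t)$ at which $\chi=1$ is an integer, so $k\le k^2\le F^2$. The integral of $k$ is the measure we had to estimate.
\end{Pf}

\begin{Cor}\label{cyl}
Each $x\in S$ is the centre of a foliated chart, of diameter less than $\rho_0$, in which $S\subset\{|z|\le\rho_1\}$ for some $\rho_1<1$. We may suppose that $\mu$ and $b$ are smooth on the closed bidisc and that $\sup|\mu|<1$.
\end{Cor}

\begin{Pf}
Let $M(\rho)>0$ be the $\nu$-measure of the closed ball of radius $\rho$ about a point of $S$. Use \eqref{iso} with a cut-off between the radii $\rho$ and $\rho+\epsilon$, and let $\epsilon\to0$. This gives $M\le C(M')^2$ for almost all small $\rho$. Since $M$ is increasing, $M(\rho)\ge\rho^2/C$. It follows that $S$ can be covered by $O(\rho^{-2})$ balls of radius $\rho$, so its three-dimensional Hausdorff measure is zero.

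Take small charts $v_m$ centred at $x$, as in \eqref{discs}. The set of $(z,m)$ with $\frac12<|z|<1$ and $v_m(z,0)\in S$ also has three-dimensional measure zero. So its image under $(z,m)\mapsto(|z|,m)\in\rr^3$ is a null set. Hence for some $m$ and $\rho$ the circle $\{|z|=\rho,\ t=0\}$ in the chart $v_m$ misses the closed set $S$. Restrict this chart to $|z|<\rho$ and small $t$, and rescale both co-ordinates.
\end{Pf}

\noindent In such a chart the divisors $Z(t)$ solve \eqref{CR} in the following sense. With the next section in mind, we allow $\mu$ and $b$ to be any bounded Borel functions which are Lipschitz in $z$, uniformly in $t$, with $\sup|\mu|<1$.

\begin{Defn}\label{multi}
An \emph{$n$-valued solution} of \eqref{CR} is a continuous map $Z$ from a disc about $t=0$ to $\Sym^n(\dd)$, together with a Borel function $\lambda(z,t)$, such that
\begin{enumerate}
\item the function $h(t)=\sum_{z\in Z(t)}(1+|\lambda(z,t)|)$ lies in $L^p$ for some $p>2$;
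\item if $\zeta=\lambda\,dt+(b-\mu\lambda)\,d\bar t$ then, for every smooth function $f(z)$,
\[d\sum_{z\in Z(t)}f(z)=\sum_{z\in Z(t)}\big(f_z\,\zeta+f_{\bar z}\,\bar\zeta\,\big)\]
in the sense of distributions.
\end{enumerate}
\end{Defn}

\noindent For $n=1$ this is an ordinary $W^{1,p}$ solution, with $\lambda=z_t$. Recall that the first $n$ power sums identify $\Sym^n(\cc)$ homeomorphically with $\cc^n$.

\begin{Prop}\label{graph}
In a chart as in \eqref{cyl}, the divisors $Z(t)$ agree for almost all small $t$ with an $n$-valued solution of \eqref{CR}, and the leaf $t=0$ has $\nu$-measure zero. If $\gamma$ is a $1$-form on the chart and $\xi$ is a compactly supported $1$-form on the $t$-disc, then
\begin{equation}\label{subst}
\int T\wedge\gamma\wedge\xi=\int_\dd\ \sum_{z\in Z(t)}\gamma_\zeta\wedge\xi ,
\end{equation}
where $\gamma_\zeta$ is obtained from $\gamma$ by substituting $\zeta,\bar\zeta$ for $dz,d\bar z$.
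\end{Prop}

\begin{Pf}
The measures $T_{jk}=i\theta_j\wedge\bar\theta_k\wedge T$ form a non-negative Hermitian matrix. Taking densities with respect to $\nu$, we get a Borel function $\lambda$ with
\[T_{21}=\lambda T_{11},\qquad|\lambda|^2T_{11}\le T_{22}.\]
Then $(\theta_2-\lambda\theta_1)\wedge\bar\theta_1\wedge T=0$. Also $(\theta_2-\lambda\theta_1)\wedge\theta_1\wedge T=0$, because $T$ has type $(1,1)$. Now $\theta_2-\lambda\theta_1=dz-\zeta$, and $\xi$ is a combination of $\theta_1$ and $\bar\theta_1$. So $(dz-\zeta)\wedge\xi\wedge T=0$. This equation, its conjugate and \eqref{slices} give \eqref{subst}.

Expanding $\int T\wedge d(f\xi)=0$ by means of \eqref{slices} and \eqref{subst} gives condition (2) of \eqref{multi}. The case $f=1$ shows that the degree of $Z(t)$ is almost everywhere equal to a constant $n$.

Let $B$ be a disc of radius $\rho$ whose double $2B$ lies in $\dd$. Apply \eqref{iso} to $\chi_1(z)\chi_2(t)$, where $\chi_1=1$ near $\{|z|\le\rho_1\}$, and $\chi_2$ equals $1$ on $B$, is supported in $2B$ and has $|d\chi_2|\le2/\rho$. By \eqref{subst}, $\mathbf M(d\chi_2\wedge T)\le C\rho^{-1}\int_{2B}h$. Hence
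\[\int_Bh^2\le C\,(T_{11}+T_{22})(\dd\times B)\le C\,\nu(\dd\times B)\le C\rho^{-2}\Big(\int_{2B}h\Big)^2 .\]
The first two inequalities show that $h\in L^2$. The last shows that $\nu(\dd\times B)\le C\int_{2B}h^2$, so leaves have measure zero. Gehring's lemma \cite[Chapter V]{Gi} states that a non-negative $h\in L^2(\dd)$ which satisfies $\int_Bh^2\le C\rho^{-2}(\int_{2B}h)^2$ for all such discs lies in $L^p_{\mathrm{loc}}$ for some $p>2$. This is condition (1). By (2), the power sums of $Z(t)$ now lie in $W^{1,p}_{\mathrm{loc}}\subset C^0$, so $Z$ is continuous after a change on a null set.
\end{Pf}

\section{Branch points}

The rest of the regularity theory is contained in one statement about functions of a single complex variable.

\begin{Prop}\label{puiseux}
If $Z$ is an $n$-valued solution of \eqref{CR}, then the number of distinct points of $Z(t)$ is the same for all sufficiently small $t\ne0$.
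\end{Prop}

\noindent The proof uses two operations on solutions.

\emph{Substitution.} For an integer $N\ge1$, the map $\tau\mapsto Z(\tau^N)$ is an $n$-valued solution of an equation of the same kind. The new $\mu,b,\lambda$ are the old ones at $(z,\tau^N)$, multiplied by $(\bar\tau/\tau)^{N-1}$, $N\bar\tau^{N-1}$ and $N\tau^{N-1}$ respectively. The new $\zeta$ is then the pull-back of the old one. The new $h$ lies in $L^p$ by a change of variables, since $p\ge2$.

\emph{Splitting.} Suppose $Z=Z'+Z''$, where $Z'$ and $Z''$ are continuous and have no point in common for $t\ne0$. Then both are solutions. Indeed, near $t_0\neq0$ we obtain (2) for $Z'$ on multiplying $f$ by a function equal to $1$ near $Z'(t_0)$ and to $0$ near $Z''(t_0)$. The identity extends over $t=0$, since a point is removable for bounded functions with gradient in $L^p$.

We also use the similarity principle, in the following form (see the Appendix).

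\begin{Lem}\label{similar}
Let $L=\partial_{\bar t}+\mu_0(t)\partial_t$, with $\mu_0$ measurable and $\sup|\mu_0|<1$. Suppose that $w$ is a vector-valued function of class $W^{1,p}$ near $0$, with $p>2$, and that $|Lw|\le h|w|$ for some $h\in L^p$. Then either $w\equiv0$ near $0$, or $w=\kappa^lw_1$ near $0$, where $l\ge0$ is an integer, $\kappa$ is a homeomorphism fixing $0$, and $w_1$ is continuous with $w_1(0)\ne0$.
\end{Lem}

\noindent{\sc Proof of \eqref{puiseux}:} We use induction on $n$, for all equations at once. There is nothing to prove if $n\le1$. For $n\ge2$, let $c(t)$ be the centre of mass of $Z(t)$, and put
\[\delta=\max_{z\in Z(t)}|z-c|,\qquad\sigma_j=\sum_{z\in Z(t)}(z-c)^j,\qquad L=\partial_{\bar t}+\mu(c(t),t)\,\partial_t .\]
At a point $z\in Z(t)$, the value of $\zeta$ on the vector $L$ is
\[\zeta(L)=b(z,t)+\big(\mu(c,t)-\mu(z,t)\big)\lambda ,\]
which differs from $b(c,t)$ by at most $Ch\delta$. The same is true of the average $Lc$ of these values. The $\sigma_j$ are polynomials in the power sums, so they lie in $W^{1,p}$, and (2) with the product rule gives
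\[L\sigma_j=j\sum_{z\in Z(t)}(z-c)^{j-1}\big(\zeta(L)-Lc\big),\qquad\text{so}\qquad|L\sigma_j|\le Ch\delta^j .\]
Let $N=n!$ and $w=(\sigma_2^{N/2},\sigma_3^{N/3},\dots,\sigma_n^{N/n})$. Since $\sigma_1=0$, the vector $w$ vanishes only when $\delta=0$. By homogeneity, $|w|$ is bounded above and below by positive multiples of $\delta^N$. Therefore
\[|Lw|\le Ch\delta^N\le Ch|w| ,\]
and \eqref{similar} applies. If $w\equiv0$ near $0$, then $Z(t)$ is a single point of multiplicity $n$ and we are done.

Otherwise write $w=\kappa^lw_1$ and substitute $t=\tau^N$. The winding number of $\kappa(\tau^N)$ about $0$ is $\pm N$, so $\kappa(\tau^N)=k(\tau)^N$ for a continuous function $k$ which vanishes only at $0$. For $\tau\ne0$ consider the rescaled divisor
\[Y(\tau)=\big\{(z-c)/k(\tau)^l\ :\ z\in Z(\tau^N)\big\}.\]
Its first power sum is zero. For $2\le j\le n$ its $j$-th power sum, raised to the power $N/j$, is a component of $w_1(\tau^N)$, and so converges as $\tau\to0$. Punctured discs are connected, so the power sum itself converges. Thus $Y(\tau)$ tends to a divisor $Y(0)$. The points of $Y(0)$ add up to zero and, as $w_1(0)\ne0$, they are not all zero. So at least two of them are distinct.

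For small $\tau$, divide $Y(\tau)$ into the points near one chosen point of $Y(0)$ and the rest. This splits $Z(\tau^N)=c+k(\tau)^lY(\tau)$ into two continuous divisors of degree less than $n$, which are disjoint for $\tau\ne0$. Both are solutions, and the inductive hypothesis applied to them completes the proof.\quad$\blacksquare$

\section{From the current to the surface}

By a \emph{simple curve} we mean a $J$-holomorphic map from a closed connected Riemann surface to $X$ which is injective outside a finite set. We identify such a curve with its image.

\begin{Prop}\label{cycle}
For every compatible $J$ there are finitely many distinct simple curves $\Sigma_i$ and positive integers $m_i$ such that $K_X$ is Poincar\'e dual to $\sum m_i[\Sigma_i]\in H_2(X;\zz)$.
\end{Prop}

\begin{Pf}
Take a chart as in \eqref{cyl} about a point of $S$, and shrink the $t$-disc so that \eqref{graph} and \eqref{puiseux} apply on all of it. Over a small disc $B$ not containing $0$ we then have $Z(t)=\sum m_j\{z_j(t)\}$, with continuous functions $z_j$ whose graphs $\Gamma_j$ are disjoint. Condition (2) of \eqref{multi}, with $f$ equal to $z$ times a cut-off, shows that $dz_j=\zeta(z_j(t),t)$. So $z_j$ is a $W^{1,p}$ solution of \eqref{CR}. It is smooth by elliptic regularity, and $\Gamma_j$ is $J$-holomorphic.

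We claim that $T=\sum m_j[\Gamma_j]$ over $B$. The difference is a closed current supported in $\{|z|\le\rho_1\}$. By \eqref{subst} it annihilates all forms $\gamma\wedge\xi$. Writing $z=x+iy$, a remaining test form $f\,dx\wedge dy$ differs by forms of that kind from the exact form $d(g\,dy)$, where $g=\int_0^xf\,dx$. This proves the claim.

The leaf $t=0$ carries no mass. So in the chart $T$ is given by integration, with locally constant multiplicity, over a smooth $J$-holomorphic curve $\Gamma$ of finite area which is a finite covering of the punctured $t$-disc. Also $S=\Gamma\cup Z(0)$ there. Each component of $\Gamma$ is a punctured disc $\tau\mapsto(z(\tau),\tau^k)$, whose conformal structure has a Beltrami coefficient of modulus $|\mu|$. As $\sup|\mu|<1$, the end $\tau\to0$ is conformally a puncture (see the Appendix). A $J$-holomorphic map of finite area extends smoothly over a puncture \cite[Theorem 4.1.2]{MS}.

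Since $S$ is compact, it follows that $S$ is an embedded $J$-holomorphic curve outside a finite set. Filling in the punctures gives simple curves $\Sigma_i$ with $T=\sum m_i[\Sigma_i]$.

It remains to identify the integral class. The section $u$ trivialises $K$ over $X\setminus S$. So $K_X$ is the image of a relative Chern class in
\[H^2(X,X\setminus S;\zz)\cong H_2(S;\zz)=\bigoplus\zz\,[\Sigma_i] ,\]
whose coefficients are the winding numbers of $u$ around the $\Sigma_i$. These equal the $m_i$, by the formula for $u$ on a leaf in the proof of \eqref{slices}.
\end{Pf}

\noindent We finish with three standard facts about simple curves in dimension four \cite[Section 2.6]{MS}, \cite[Chapter 2]{Wendl}. Here $g$ is the genus of the domain of $\Sigma$.
\begin{itemize}
\item Distinct simple curves have non-negative intersection number, which is zero only if they are disjoint.
\item $\Sigma^2+K_X\cdot\Sigma\ge2g-2$, with equality only if $\Sigma$ is embedded.
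\item For generic compatible $J$, every simple curve has non-negative index: $g-1-K_X\cdot\Sigma\ge0$.
\end{itemize}

\noindent{\sc Proof of \eqref{main}:} Apply \eqref{cycle} to a generic $J$, and put $n_i=\sum_{j\ne i}m_j\,\Sigma_j\cdot\Sigma_i\ge0$. Then $K_X\cdot\Sigma_i=m_i\Sigma_i^2+n_i$, so
\[(1-m_i)\Sigma_i^2-n_i=\Sigma_i^2-K_X\cdot\Sigma_i\ge2(g_i-1-K_X\cdot\Sigma_i)\ge0 .\]

If $\Sigma_i^2\ge0$, equality must hold throughout. Then $\Sigma_i$ is embedded and disjoint from the other curves, and either $m_i=1$ or $\Sigma_i^2=0$.

If $\Sigma_i^2<0$, then $K_X\cdot\Sigma_i\le\Sigma_i^2\le-1$. The adjunction inequality forces $\Sigma_i$ to be an embedded sphere with $K_X\cdot\Sigma_i=\Sigma_i^2=-1$, and so $m_i=1+n_i$. If $\Sigma_i$ met another curve $\Sigma_j$, that curve would also have negative square. We would then have both $m_i>m_j$ and $m_j>m_i$. So $n_i=0$ and $m_i=1$.

The $\Sigma_i$ are thus disjoint embedded symplectic surfaces, and those with $m_i>1$ have trivial normal bundle. Replace each of the latter by $m_i$ disjoint parallel copies, close enough to it to be symplectic. The union is the required surface.\quad$\blacksquare$

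\begin{Rmk}
The hypothesis on $b_+$ and the choice $E=K$ were used only to obtain solutions of \eqref{SW}. So \eqref{cycle} holds for $c_1(E)$ whenever the equations on $E$ have solutions for arbitrarily large $r$. The argument does not count curves, and it does not recover Taubes' equality of the Seiberg-Witten and Gromov invariants.
\end{Rmk}

\section{Appendix}

Both lemmas proved here are standard. We give the arguments in order to have exactly the statements used above.

\subsection{Families of discs}

\noindent{\sc Proof of \eqref{discs}:} Choose co-ordinates in $\cc^2$ with $x=0$, $J(0)=i$ and $\ell=\cc\times\{0\}$. A map $v$ from the disc is $J$-holomorphic when $v_{\bar z}+Q(v)\overline{v_z}=0$, for a smooth matrix function $Q$ with $Q(0)=0$. After a dilation, $Q$ is as small as we wish in $C^3$ on the ball of radius $10$. Let $P$ be the Cauchy transform on $\dd$, normalised by subtracting its value at $0$. The map
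\[\Psi(v)=v+P\big(Q(v)\overline{v_z}\big)\]
is smooth and $C^1$-close to the identity on a large bounded set in $C^{1,1/2}(\overline\dd;\cc^2)$. It preserves $v(0)$, and $v$ is $J$-holomorphic exactly when $\Psi(v)$ is holomorphic. Let $v_m(\cdot,t)$ be the preimage under $\Psi$ of the affine disc $z\mapsto(z,t+mz)$. Then $v_m(z,t)$ is smooth in $(z,t,m)$, by elliptic regularity, and is $C^1$-close to $(z,t+mz)$. All the assertions follow from the corresponding properties of this model.\quad$\blacksquare$

\subsection{The Beltrami operator}

Let $L=\partial_{\bar t}+\mu_0\partial_t$ on a disc about $0$, with $\mu_0$ measurable and $\sup|\mu_0|<1$. We quote two classical facts \cite[Chapter 5]{AIM}.
\begin{itemize}
\item For $p>2$ close enough to $2$, the operator $L$ has a bounded right inverse $P:L^p\to W^{1,p}$.
\item There is a homeomorphism $\kappa$ of the disc onto a plane domain, fixing $0$, such that the local $W^{1,2}$ solutions of $Lf=0$ are the holomorphic functions of $\kappa$.
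\end{itemize}
The second fact provides the holomorphic co-ordinate at the punctures in the proof of \eqref{cycle}.

\medskip
\noindent{\sc Proof of \eqref{similar}:} Decrease $p$ if necessary. We can write $Lw=Hw$ for a measurable matrix function $H$ with $|H|\le h$. Replace $H$ by zero outside a small disc about $0$, so that its $L^p$ norm is small. Since $W^{1,p}\subset C^0$, the equation $\Phi=1+P(H\Phi)$ can be solved by contraction in $C^0$. The solution is an invertible matrix function of class $W^{1,p}$ with $L\Phi=H\Phi$. Near $0$ we have $L(\Phi^{-1}w)=0$, so $w=\Phi\cdot G(\kappa)$ with $G$ holomorphic and vector-valued. If $G\not\equiv0$, take $l$ to be its order of vanishing at $0$.\quad$\blacksquare$

\end{document}
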